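# Local limits of random $k$-SAT solutions up to the satisfiability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a uniformly chosen solution of a random $k$-SAT formula. We prove that it has a deterministic local weak limit for every $k\ge3$ and every clause density below the satisfiability threshold, the condensation phase included. All but an exponentially small fraction of the solutions have nearly the same local statistics, and the limit is continuous in the density. As a consequence, the marginal of a variable and the overlap of two solutions converge in distribution. The main step is a differentiability theorem for the entropy under local perturbations.

**Key words:** random $k$-SAT, local weak convergence, overlap, condensation, interpolation, strict convexity.

**MSC Classification (2020):** 60C05, 60K35, 68Q87, 82B44.

## 1 Introduction

We study the uniform measure on the solutions of a random $k$-SAT formula with $n$ variables and about $\alpha n$ clauses. Carenini [4] proved that for every $k\ge3$ there is a threshold $\alpha_k\in(0,\infty)$: with high probability the formula is satisfiable if $\alpha<\alpha_k$ and unsatisfiable if $\alpha>\alpha_k$. Another proof is in [16]. Below the threshold, the cavity method [13] describes a typical solution through limiting objects: the law of the assignment around a typical variable, the law of the marginals, and the law of the overlap. Their existence is a basic problem. It is most delicate in the condensation phase, where correlations are not expected to decay.

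In this paper we prove that these three limits exist for all $k\ge3$ and all $0<\alpha<\alpha_k$ (Theorems 5.1 and 5.2). There are no exceptional densities, no subsequences, and no perturbation of the model. We identify the local limit as a derivative of an entropy, but we do not obtain an explicit formula for it.

We first relax the formula by allowing a costly wildcard value, and we reward the occurrences of a given local pattern. We then interpolate between subsystems with opposite rewards, by the method of [12, 10, 3]. The reward destroys the sign of the interpolation derivative. However, strict convexity of $x^k$ forces the subsystems to have nearly the same local statistics, and this excludes a corner in the free energy. Excluding corners through strict convexity of the nonlinearity is a known technique for Hamilton–Jacobi equations; see [2, Chapter II] and [9, Proposition 4.1]. The hard constraints are the main difficulty, since one clause can destroy every solution. We need estimates that are uniform in the wildcard cost, and we must show that costly wildcards create little entropy. Both rest on the replacement of short clauses by ordinary ones, developed in [11, 1, 4, 16].

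Earlier descriptions of the uniform measure concern the replica symmetric regime. The Gibbs uniqueness region is treated in [15, 5]. Replica symmetry up to density $2^k/\mathrm{poly}(k)$ is proved in [6], and a local limit given by a tree recursion is obtained for a range of densities in [21]. For large $k$, the paper [8] locates the condensation threshold and shows that the tree predictions fail above it. For other constraint satisfaction problems, local limits are known up to condensation [7]. The closest result beyond condensation is due to Sly and Sohn [20]. They determine the local limit explicitly, with optimal fluctuations, for regular NAE-SAT with large $k$. At positive temperature the free energy of $k$-SAT is given by the Mézard–Parisi formula [18], whose proof describes perturbed Gibbs measures along subsequences. To our knowledge, convergence throughout the satisfiable phase of $k$-SAT was not known for any $k\ge3$.

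Section 2 defines the model and its relaxation. Section 3 establishes the interpolation identities and compares the relaxed and true entropies. Section 4 proves the differentiability theorem, and Section 5 derives the limit theorems from it. Three technical proofs are given in the appendix.

## 2 Formulation of the problem

Fix $k\ge3$. A *clause* is an ordered $k$-tuple of literals, and a *short clause* is an ordered $(k-1)$-tuple. Repetitions are allowed. The formula $F_{n,m}$ consists of $m$ independent uniform clauses on $n$ variables, and we always assume $m/n\to\alpha>0$. We write $F_n(\alpha)$ when the number of clauses is Poisson with mean $\alpha n$. Let $Z(F)$ be the number of solutions $\sigma\in\{+,-\}^n$ of $F$, and let $\mu_F$ be the uniform measure on them. "Whp" means with probability tending to one.

Two variables are adjacent if they share a clause.

**Definition 2.1.** The neighbourhood $N_r(F,v)$ consists of the variables at distance at most $r$ from the root $v$ and of all clauses containing one of them. Literals on other variables are replaced by blanks. We identify neighbourhoods under isomorphisms preserving the root, the positions and the signs. An *$r$-pattern* is a neighbourhood whose variable–clause incidence multigraph is a tree. Marking the variables with their values in $\sigma$ gives $N_r(F,\sigma,v)$, and we set
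$$L_r(F,\sigma)=\frac1n\sum_{v}\delta_{N_r(F,\sigma,v)}.$$

In a pattern, each clause has either no blank or exactly $k-1$ blanks. It is standard that $\mathbb P(N_r(F_{n,m},1)=T)\to\pi_\alpha(T)$, where $\pi_\alpha$ is a probability measure on $r$-patterns. It comes from the Galton–Watson formula in which every variable produces a Poisson$(k\alpha)$ number of clauses, each with $k-1$ new variables, with uniform positions and signs.

We now define the relaxation. In a configuration $\sigma\in\{+,-,*\}^n$, a literal on a variable of value $*$ is never false. A clause is *satisfied* unless all its literals are false. Let $|\sigma|_*$ be the number of wildcards $*$. (A third value also appears in survey propagation [14], with different rules.)

Fix an $r$-pattern $T$ and a marking $\tau$ of its variables by $\pm$. Let $f_v$ be the indicator of $N_r(F,\sigma,v)=(T,\tau)$. For $\beta\ge1$ and numbers $\varepsilon_v\in[-1,1]$, put
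$$Z_\beta(F,(\varepsilon_v))=\sum_{\sigma\in\{+,-,*\}^n\text{ satisfying }F}\exp\Big(-\beta|\sigma|_*+\sum_v\varepsilon_vf_v\Big).$$
Brackets $\langle\cdot\rangle$ denote averages over independent samples $\sigma^1,\sigma^2,\dots$ from the associated Gibbs measure. We write $Z_\beta(F,\varepsilon)$ when all $\varepsilon_v$ equal $\varepsilon$, and we define
$$p_n^\beta(\alpha,\varepsilon)=\frac1n\,\mathbb E\log Z_\beta(F_n(\alpha),\varepsilon).$$
This function is convex and $1$-Lipschitz in $\varepsilon$, and nonincreasing in $\beta$.

Constants denoted by $C$ or implied by $O(\cdot)$ may depend on $k$, on $(T,\tau)$ and on a fixed compact range of densities. **They do not depend on $\beta$.**

## 3 Some properties of the free energy

**Lemma 3.1.** *Adding one clause, or changing the value of one variable, changes at most $C$ of the $f_v$. If $1_K$ is the indicator that a clause $K$ is satisfied, then*
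$$\log\frac{Z_\beta(F\wedge K,(\varepsilon_v))}{Z_\beta(F,(\varepsilon_v))}=\log\langle1_K\rangle+O(\max_v|\varepsilon_v|),\qquad \langle 1_K\rangle\ge e^{-\beta-C}.$$

*Proof.* Let $\Delta$ be the largest degree of a variable in $T$. If $f_v$ changes, then $v$ has neighbourhood $T$ before or after the operation. Hence $v$ is joined in $F$ to an affected variable by a path of length at most $r$ whose variables all have degree at most $\Delta$. There are at most $C$ such $v$. This proves the first two claims.

Setting a given variable of $K$ to $*$ is an at most three-to-one map on configurations. It multiplies the weight by at least $e^{-\beta-C}$, and its image satisfies $K$. This proves the last claim. ∎

It follows that $p_n^\beta$ is $(\beta+C)$-Lipschitz in $\alpha$. The bounded differences inequality gives
$$\tfrac1n\log Z_\beta(F_{n,m},\varepsilon)-p_n^\beta(\alpha,\varepsilon)\longrightarrow0\quad\text{in probability}.\tag{3.1}$$

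### 3.1 The interpolation

Partition $M$ variables into blocks $V_j$, $j\ge1$, of sizes $n_j$. Put $w_j=n_j/M$ and give each block a sign $\gamma_j=\pm1$. For $t\in[0,1]$, let $F_t$ consist of the following independent families:

- for each $j$, a Poisson$(t\alpha n_j)$ number of uniform clauses on $V_j$, called *internal*;
- a Poisson$((1-t)\alpha M)$ number of uniform clauses on the set $V_0$ of all variables.

Take $\varepsilon_v=\gamma_j\varepsilon$ on $V_j$, with $0\le\varepsilon\le1$, and set
$$\Phi(t,\alpha,\varepsilon)=\frac1M\,\mathbb E\log Z_\beta(F_t,(\varepsilon_v)).$$
At the endpoints,
$$\Phi(1,\alpha,\varepsilon)=\sum_jw_j\,p^\beta_{n_j}(\alpha,\gamma_j\varepsilon),\qquad\Phi(0,\alpha,0)=p_M^\beta(\alpha,0).\tag{3.2}$$

For $j\ge0$, let $D_j$ be the expected decrease of $\log Z_\beta$ when a uniform clause on $V_j$ is added to $F_t$. Let $x_{j,\ell}$ be the fraction of literals on $V_j$ that are false in all of $\sigma^1,\dots,\sigma^\ell$. Sums over $j$ run over the blocks, so that $x_{0,\ell}=\sum_jw_jx_{j,\ell}$.

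**Lemma 3.2.** *We have $D_j\ge-C\varepsilon$ for all $j\ge0$, and*
$$D:=-\partial_\alpha\Phi=t\sum_jw_jD_j+(1-t)D_0,\qquad\partial_t\Phi=-\alpha R+O(\varepsilon),\tag{3.3}$$
*where*
$$R:=\sum_{\ell\ge1}\frac1\ell\,\mathbb E\Big\langle\sum_jw_jx_{j,\ell}^k-x_{0,\ell}^k\Big\rangle\ \ge\ \sum_{\ell\ge1}\frac1\ell\sum_jw_j\,\mathbb E\big\langle|x_{j,\ell}-x_{0,\ell}|^k\big\rangle.\tag{3.4}$$

*Proof.* Differentiating the Poisson means gives the formula for $D$, as well as $\partial_t\Phi=-\alpha(\sum_jw_jD_j-D_0)$. For a uniform clause $K$ on $V_j$, the mean of $(1-\langle1_K\rangle)^\ell$ is $\langle x_{j,\ell}^k\rangle$. Expanding the logarithm in Lemma 3.1, we get
$$D_j=\sum_{\ell\ge1}\frac1\ell\,\mathbb E\langle x_{j,\ell}^k\rangle+O(\varepsilon),$$
with a convergent series. This gives the lower bound on $D_j$ and (3.3). Finally, (3.4) follows from the inequality $x^k-y^k-ky^{k-1}(x-y)\ge|x-y|^k$ for $x,y\ge0$. ∎

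In particular, $\Phi(t,\alpha,0)$ is nonincreasing in $t$. This also yields a concavity property, similar to the one that Salez [19] obtained for degree distributions.

**Proposition 3.3.** *The limit $p^\beta(\alpha)=\lim_np_n^\beta(\alpha,0)$ exists locally uniformly in $\alpha$. The function $y\mapsto y\,p^\beta(y^{k-1})$ is concave on $(0,\infty)$.*

*Proof.* By (3.2) with two blocks, $np_n^\beta(\alpha,0)$ is superadditive. Hence the limit exists, and the Lipschitz bound makes it locally uniform.

The monotonicity in $t$ holds, with the same proof, if some variables are dummies fixed to $*$ at no cost. Take positive rationals $y_1,y_2$ and an integer $b\ge y_1,y_2$. Use density $b^{k-1}$ and two blocks of $bN$ variables, with $y_iN$ ordinary variables in block $i$. Clauses containing a dummy can be discarded. At $t=1$, block $i$ is then $F_{y_iN}(y_i^{k-1})$. At $t=0$ we obtain $F_{2yN}(y^{k-1})$, where $y=(y_1+y_2)/2$. Letting $N\to\infty$ gives midpoint concavity at rational points, and continuity completes the proof. ∎

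Define
$$s(\alpha)=\inf_{\beta}p^\beta(\alpha)\in[-\infty,\log2],\qquad\alpha_*=\sup\{\alpha\ge0:s(\alpha)>0\}.$$
The function $s$ is nonincreasing. The concavity in Proposition 3.3 passes to the limit, so $s$ is locally Lipschitz on $(0,\alpha_*)$.

### 3.2 Removing the wildcards

The next lemma is a weighted form of clause replacement. The method goes back to Friedgut [11, Lemma 5.7]. The factor $k^d$ appears in [1], and the quantitative comparison follows [4, 16]. If $A$ is a measure on configurations, $A(G)$ denotes the mass of those satisfying $G$.

**Lemma 3.4.** *Let $A$ be a finite measure on configurations, and let $z>0$ and $d,g\ge1$. Let $Q_1,\dots,Q_d$ be uniform short clauses and $K_1,\dots,K_{dg}$ uniform clauses, all independent and on the same set of variables. Then*
$$\mathbb P\big(A(Q_1\wedge\dots\wedge Q_d)\le z\big)\le\mathbb P\big(A(K_1\wedge\dots\wedge K_{dg})\le k^dz\big)+d\,(2/g)^{k-1}.$$

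Write $\log^+x=\log\max(x,1)$.

**Proposition 3.5.** *For each $\bar\alpha>0$ there is $C$ such that, for all $n\ge2$ and $\beta\ge1$,*
$$\frac1n\int_0^{\bar\alpha}\mathbb E\big[\log^+Z_\beta(F_n(\alpha),0)-\log^+Z(F_n(\alpha))\big]\,d\alpha\le C\big(\beta^{-1/4}+n^{-1}\big).$$

Both statements are proved in the appendix. They identify $s$ as the entropy of the solutions. Abbe and Montanari [1] proved that this entropy exists outside a countable set of densities, under a decay assumption on the probability of unsatisfiability. We need its identification with $s$ at every density.

**Proposition 3.6.** *We have $\alpha_*=\alpha_k$. For $0<\alpha<\alpha_k$, $\frac1n\log^+Z(F_{n,m})\to s(\alpha)>0$ in probability.*

*Proof.* Let $\alpha<\alpha'<\alpha''<\alpha_*$. For $a\in[\alpha',\alpha'']$, we can couple the formulas so that $F_n(a)$ contains $F_{n,m}$ whp. Averaging over $a$ and using Proposition 3.5 gives
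$$\liminf_n\frac1n\,\mathbb E\log^+Z(F_{n,m})\ge p^\beta(\alpha'')-\frac{C\beta^{-1/4}}{\alpha''-\alpha'}.$$
Let $\beta\to\infty$ and then $\alpha''\downarrow\alpha$. The left side is therefore at least $s(\alpha)$. On the other hand, $Z\le Z_\beta$ and (3.1) give $\frac1n\log^+Z\le s(\alpha)+\delta$ whp, for each $\delta>0$. The random variable is bounded, so it converges in probability.

Now let $\alpha>\alpha_*$. Whp there are at least $cn$ isolated variables, for some $c>0$, and then satisfiability implies $Z\ge2^{cn}$. But $s(\alpha)\le0$, so $Z_\beta<2^{cn}$ whp for large $\beta$. The formula is thus unsatisfiable whp, and $\alpha_*=\alpha_k$. ∎

## 4 Regularity of the tilted entropy

For $0<\alpha<\alpha_k$, define
$$q^\beta_\alpha(\varepsilon)=\limsup_np_n^\beta(\alpha,\varepsilon),\qquad q_\alpha(\varepsilon)=\lim_{\beta\to\infty}q_\alpha^\beta(\varepsilon).$$
The function $q_\alpha$ is convex and $1$-Lipschitz, and $q_\alpha(0)=s(\alpha)$. We show that it has no corner at $0$.

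We use the block model with $t\in[1/2,1]$ and with the density in a compact subset of $(0,\infty)$. Let $N=\min_jn_j$. In this section, $o(1)$ tends to zero as $N\to\infty$ with $\beta$ and the auxiliary parameters fixed. In the next two lemmas it is uniform in the partition and in $(t,\alpha,\varepsilon)$.

Let $T$ have $u$ variables and $d$ clauses with blanks. Fill the blanks with short clauses $Q_1,\dots,Q_d$ on the variables of $F_t$, treating the variables of $T$ as new ones. For a configuration $\sigma$ of $F_t$, put
$$W(\sigma)=\sum_{\xi\in\{+,-,*\}^u}e^{-\beta|\xi|_*}\,\mathbf 1\{(\xi,\sigma)\text{ satisfies the filled pattern}\}.$$
Let $W_\tau$ be the same sum restricted to those $\xi$ with $(T,\xi)\cong(T,\tau)$. Then $0\le W_\tau\le W\le3^u$ and $W>0$. The clauses without blanks form a tree, so they have a solution without wildcards. Hence
$$W\ge1_{Q_1\wedge\dots\wedge Q_d}.\tag{4.1}$$
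Let $\mathbb E_j$ and $\mathbb P_j$ refer to $F_t$ together with independent uniform $Q_1,\dots,Q_d$ on $V_j$. The following cavity formula is proved in the appendix.

**Lemma 4.1.** *For $j\ge1$ and $v\in V_j$,*
$$\mathbb E\langle f_v\rangle=\pi_\alpha(T)\,\mathbb E_j\frac{\langle W_\tau\rangle}{\langle W\rangle}+O(1-t+\varepsilon)+o(1).$$

We next show that the right side hardly depends on $j$ when $R$ is small. The denominator has no pointwise lower bound that is uniform in $\beta$, and we control it through $D$.

**Lemma 4.2.** *Suppose that $\sum_jw_j\gamma_j=0$. For every $\zeta>0$ there is $C_\zeta$, independent of $\beta$, such that*
$$|\partial_\varepsilon\Phi|\le C(1-t+\varepsilon)+\zeta(D+C)+C_\zeta R^{1/k}+o(1).$$

*Proof.* We have $\partial_\varepsilon\Phi=\sum_jw_j\gamma_j\mathbb E\langle f_{v_j}\rangle$ for any choice of $v_j\in V_j$. A term independent of $j$ cancels in this sum. By Lemma 4.1 it is enough to compare the numbers $\mathbb E_j[\langle W_\tau\rangle/\langle W\rangle]$ with a common value. They coincide if $d=0$, so assume $d\ge1$.

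*Step 1: the denominator.* For $0<\eta\le k^{-4d}$,
$$0\le\frac{\langle W_\tau\rangle}{\langle W\rangle}-\frac{\langle W_\tau\rangle}{\langle W\rangle+\eta}\le\sqrt\eta+\mathbf 1\{\langle W\rangle\le\sqrt\eta\}.$$
Fix $g\ge1$ and add uniform clauses $K_1,\dots,K_{dg}$ on $V_j$, one at a time. The number of internal clauses of $V_j$ is Poisson with mean at least $\alpha N/2$. Adding a bounded number of them changes the law of $F_t$ by $o(1)$ in total variation. Each increment of $\log Z_\beta$ is bounded by $\beta+C$, so each expected decrease equals $D_j+o(1)$. By Lemma 3.1,
$$\mathbb E\big[-\log\langle1_{K_1\wedge\dots\wedge K_{dg}}\rangle\big]\le dg(D_j+C)+o(1).$$
Now (4.1), Lemma 3.4 and Markov's inequality give
$$\mathbb P_j(\langle W\rangle\le\sqrt\eta)\le\frac{4dg(D_j+C)}{\log(1/\eta)}+d(2/g)^{k-1}+o(1).$$
Since $t\ge1/2$, Lemma 3.2 gives $\sum_jw_jD_j\le2D+C$. Choose first $g$ large and then $\eta$ small, both independently of $\beta$. We obtain
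$$\sum_jw_j\,\mathbb E_j\Big|\frac{\langle W_\tau\rangle}{\langle W\rangle}-\frac{\langle W_\tau\rangle}{\langle W\rangle+\eta}\Big|\le\zeta(D+C)+o(1).\tag{4.2}$$

*Step 2: comparison of the blocks.* Choose a polynomial $P$ with $|P(y,z)-y/(z+\eta)|\le\zeta$ on $[0,3^u]^2$. Both $W$ and $W_\tau$ are multilinear polynomials in the indicators that $Q_1,\dots,Q_d$ are violated. Their coefficients are bounded independently of $\beta$. Thus $P(\langle W_\tau\rangle,\langle W\rangle)$ is a linear combination of terms
$$\Big\langle\prod_{b=1}^d\mathbf 1\{Q_b\text{ is violated by }\sigma^i\text{ for all }i\in I_b\}\Big\rangle,\qquad I_b\subset\{1,\dots,\deg P\},$$
and the absolute values of the coefficients sum to at most $C_\zeta$.

Let $x_j(I)$ be the fraction of literals on $V_j$ that are false in every $\sigma^i$, $i\in I$. Averaging the term above over short clauses on $V_j$ gives $\langle\prod_bx_j(I_b)^{k-1}\rangle$. Replacing $j$ by $0$ changes this by at most $(k-1)\sum_b\langle|x_j(I_b)-x_0(I_b)|\rangle$. By Jensen's inequality and (3.4),
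$$\sum_jw_j\,\mathbb E\langle|x_j(I)-x_0(I)|\rangle\le(|I|R)^{1/k}.$$
Therefore
$$\sum_jw_j\big|\mathbb E_jP(\langle W_\tau\rangle,\langle W\rangle)-\mathbb E_0P(\langle W_\tau\rangle,\langle W\rangle)\big|\le C_\zeta R^{1/k}.$$
Together with (4.2), this proves the lemma. ∎

**Theorem 4.3.** *For every $0<\alpha<\alpha_k$ and every marked pattern $(T,\tau)$, the function $q_\alpha$ is differentiable at $0$.*

*Proof.* Fix $\beta\ge1$, $\zeta>0$, $h\in(0,1/2]$ and $0<\varepsilon\le\min(1,\alpha)$. Take $n'$ blocks of size $n$ with sign $+1$, and $n$ blocks of size $n'$ with sign $-1$. Then $\sum_jw_j\gamma_j=0$, and
$$\Phi(1,\alpha,\varepsilon)=\tfrac12\big(p_n^\beta(\alpha,\varepsilon)+p_{n'}^\beta(\alpha,-\varepsilon)\big).$$
Let $\operatorname{Av}$ denote the average over
$$(t,a,e)\in[1-h,1]\times[\alpha-h\varepsilon,\alpha]\times[0,\varepsilon].$$
By (3.2), Proposition 3.3 and monotonicity in $t$, we have $\Phi(t,a,0)=p^\beta(a)+o(1)$ uniformly. Hence $|\Phi(t,a,e)-p^\beta(a)|\le\varepsilon+o(1)$ on this box. Integrating the identities (3.3) in $t$ and in $a$ gives
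$$\operatorname{Av}R\le\frac{C\varepsilon}h+o(1),\qquad\operatorname{Av}D\le\Lambda_\beta+\frac2h+o(1),\tag{4.3}$$
where $\Lambda_\beta=(p^\beta(\alpha-h\varepsilon)-p^\beta(\alpha))/(h\varepsilon)$.

By Lemma 3.2, both $\partial_t\Phi$ and $\partial_\alpha\Phi$ are at most $C\varepsilon$ on the box. For all $(t,a)$ in its range we therefore have
$$\Phi(1,\alpha,\varepsilon)\le\Phi(t,a,\varepsilon)+Ch\varepsilon\le p^\beta(\alpha)+(\Lambda_\beta+C)h\varepsilon+\int_0^\varepsilon\partial_\varepsilon\Phi(t,a,e)\,de+o(1).$$
Average this over $(t,a)$, and apply Lemma 4.2, Jensen's inequality and (4.3). Let $n$ and $n'$ tend to infinity along sequences realizing $q^\beta_\alpha(\varepsilon)$ and $q^\beta_\alpha(-\varepsilon)$, respectively. Then let $\beta\to\infty$. The limit of $\Lambda_\beta$ is at most the Lipschitz constant $\Lambda$ of $s$ on $[\alpha/2,\alpha]$. We obtain
$$\frac{q_\alpha(\varepsilon)+q_\alpha(-\varepsilon)-2q_\alpha(0)}{2\varepsilon}\le(\Lambda+C)h+C\varepsilon+\zeta\Big(\Lambda+\frac2h+C\Big)+C_\zeta\Big(\frac{C\varepsilon}h\Big)^{1/k}.$$
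Let $\varepsilon\to0$, then $\zeta\to0$, then $h\to0$. The two one-sided derivatives of the convex function $q_\alpha$ at $0$ agree. ∎

## 5 Existence and characterization of the limits

### 5.1 The local limit

**Theorem 5.1.** *Let $k\ge3$ and $0<\alpha<\alpha_k$. There is a law $\nu_\alpha$ of a Galton–Watson formula together with a solution of it, whose depth-$r$ marginals $\nu_{\alpha,r}$ have the following properties.*

1. *For all $r\ge0$ and $\delta>0$ there is $c>0$ such that, if $m/n\to\alpha$, then whp $F=F_{n,m}$ is satisfiable and*
$$\mu_F\big(\|L_r(F,\sigma)-\nu_{\alpha,r}\|_{TV}>\delta\big)\le e^{-cn}.$$
2. *The mass $\nu_{\alpha,r}(T,\tau)$ equals the derivative $q_\alpha'(0)$ associated with $(T,\tau)$.*
3. *The map $\alpha\mapsto\nu_{\alpha,r}$ is continuous in total variation on $(0,\alpha_k)$.*

*Proof.* Fix $(T,\tau)$ and $\delta>0$, and put $a=q'_\alpha(0)$. By Theorem 4.3, we can choose $\varepsilon>0$ and then $\beta$ so that
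$$q_\alpha^\beta(\pm\varepsilon)<s(\alpha)\pm a\varepsilon+\delta\varepsilon/4.\tag{5.1}$$
The number of solutions with $\pm(\frac1n\sum_vf_v-a)\ge\delta$ is at most $Z_\beta(F,\pm\varepsilon)e^{-n(\pm a\varepsilon+\delta\varepsilon)}$. By (3.1) and (5.1), this is whp at most $e^{n(s(\alpha)-\delta\varepsilon/2)}$. By Proposition 3.6, whp $Z(F)\ge e^{n(s(\alpha)-\delta\varepsilon/4)}$. Thus whp
$$\mu_F\big(|L_r(F,\sigma)(T,\tau)-a|\ge\delta\big)\le2e^{-\delta\varepsilon n/4}.\tag{5.2}$$

Define $\nu_{\alpha,r}(T,\tau)=a$. Summing (5.2) over the finitely many markings of $T$ shows that their masses add up to $\pi_\alpha(T)$. So $\nu_{\alpha,r}$ is a probability measure. Applying (5.2) to finitely many marked patterns carrying almost all its mass proves the first property. The measures $\nu_{\alpha,r}$ are consistent in $r$ because the $L_r$ are, and they therefore define $\nu_\alpha$.

Finally, $q^\beta_\alpha(\pm\varepsilon)$ and $s(\alpha)$ are continuous in $\alpha$. Hence (5.1) holds at all $\alpha'$ close to $\alpha$, with the same $a,\varepsilon,\beta$. Then (5.2) at $\alpha'$ gives $|\nu_{\alpha',r}(T,\tau)-a|\le\delta$. Scheffé's lemma gives the third property. ∎

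### 5.2 Marginals and overlaps

Theorem 5.1 concerns a single solution and bounded distances. It also controls correlations between distant variables, because the formula contains many small trees that act as probes. In this subsection $\langle\cdot\rangle$ is the average under $\mu_F$, and we identify $\pm$ with $\pm1$.

**Theorem 5.2.** *Let $k\ge3$ and $m/n\to\alpha\in(0,\alpha_k)$, and condition $F=F_{n,m}$ on being satisfiable. The following limits exist and depend only on $k$ and $\alpha$.*

1. *For every $j\ge1$, the correlation $\langle\sigma_1\cdots\sigma_j\rangle$ converges in distribution. In particular, so does the marginal $\mu_F(\sigma_1=+)$.*
2. *Let $\sigma^1,\dots,\sigma^\ell$ be independent uniform solutions of $F$. Their overlap $\frac1n\sum_v\sigma_v^1\cdots\sigma_v^\ell$ converges in distribution, under the joint law of the formula and the solutions.*

*Proof.* For $c\in\mathbb R^j$ put
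$$Y_c=\Big\langle\prod_{i=1}^j\big(1-c_i\mathbf 1\{\sigma_i=-\}\big)\Big\rangle.$$
We show that $\mathbb EY_c^\ell$ converges for all $c$ and $\ell$. At $c=(2,\dots,2)$ we have $Y_c=\langle\sigma_1\cdots\sigma_j\rangle$, and the $j$-th moment of the overlap is $\mathbb EY_c^\ell+O(1/n)$. Both claims then follow by the method of moments.

*The probe.* A *pendant clause* at a literal consists of that literal and $k-1$ new variables. Summing over the new variables weights the value that falsifies the literal by $a=1-2^{1-k}$, relative to the other value. Let $G$ consist of the clauses
$$\neg y\vee x_i\vee w_{i,1}\vee\dots\vee w_{i,k-2},\qquad i=1,\dots,j,$$
together with $l_0$ pendant clauses at $\neg y$ and $l_i$ pendant clauses at $w_{i,1}$. All variables other than $x_1,\dots,x_j$ are called *private*. Attach $G$ to $F$ by identifying $x_i$ with the $i$-th variable. This does not affect satisfiability. A uniform solution of the enlarged formula has $y=+$ with probability
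$$\frac{zY_c}{1+zY_c},\qquad\text{where}\quad z=a^{l_0},\quad c_i=2^{3-k}\frac{a^{l_i}}{1+a^{l_i}}.\tag{5.3}$$

*Counting probes.* Let $G$ have $u$ private variables and $b$ clauses. It is a tree, so $u+j=(k-1)b+1$. A *copy* of $G$ in $F'=F_{n+u,m+b}$ is an embedding, preserving positions and signs, whose private variables occur in no other clause. Let $S$ count the copies with $y=+$ in a uniform solution of $F'$, with $S=0$ if $F'$ is unsatisfiable. The number of such copies that map $y$ to a given $v$ is a bounded function of $N_2(F',\sigma,v)$. By Theorem 5.1, $\mathbb ES/n$ converges.

Conditionally on a specified embedding being a copy, the rest of $F'$ is distributed as $F_{n,m}$. With falling factorials, the expected number of copies is
$$(n+u)_{u+j}\,(m+b)_b\,(2n+2u)^{-kb}\Big(\frac n{n+u}\Big)^{km}\sim n\,\alpha^b2^{-kb}e^{-k\alpha u}.$$
Since $F_{n,m}$ is satisfiable whp, it follows that $\mathbb E[zY_c/(1+zY_c)]$ converges for all $z$ and $c$ in (5.3).

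*Continuation.* For these $c$ we have $0\le Y_c\le1$. The expectations are therefore analytic and locally uniformly bounded in $|z|<1$. They converge at the points $a^{l_0}$, which accumulate at $0$. By Vitali's theorem their Taylor coefficients converge, so each $\mathbb EY_c^\ell$ converges. Finally, $\mathbb EY_c^\ell$ is a polynomial of degree at most $\ell$ in each $c_i$. It converges on a product of infinite sets, and hence for every $c$ by Lagrange interpolation. ∎

**Remark 5.3.** Both theorems hold, with the same limits, when each clause must have $k$ distinct variables. This amounts to conditioning on an event of probability bounded away from zero, so Theorem 5.1 carries over. The count of probes has the same asymptotics.

**Remark 5.4.** We do not claim that $\nu_\alpha$ is given by the replica symmetric tree recursion, that individual marginals are determined by local neighbourhoods, or that the overlap concentrates. The theorems are thus compatible with the failure of the tree predictions beyond condensation [8].

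## A Appendix: Technical proofs

**Proof of Lemma 3.4.** It suffices to treat $d=1$. The general case follows by replacing the $Q_i$ one at a time, conditionally on all other clauses, and multiplying the level by $k$ at each step.

We may assume that the total mass of $A$ exceeds $kz$. Call a literal *dead* if the configurations in which it is not false have mass at most $z$. Let $b$ be the fraction of dead literals. A literal and its negation cannot both be dead, so $b\le1/2$.

The event $A(Q_1)\le z$ requires all literals of $Q_1$ to be dead, so it has probability at most $b^{k-1}$. If $b<2/g$, we are done. Otherwise, note that a clause $K$ made of dead literals has $A(K)\le kz$. One of $K_1,\dots,K_g$ is such a clause with probability
$$1-(1-b^k)^g\ge\frac{gb^k}{1+gb^k}\ge\frac{2b^{k-1}}{1+2b^{k-1}}\ge b^{k-1}.\qquad∎$$

**Proof of Proposition 3.5.** We allow the wildcard at one variable at a time. Erasing a variable, and measuring its effect by the survival time under further clauses, are devices from the work on the satisfiability hitting time [16, 17].

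Fix $i\in\{1,\dots,n\}$. Let $Y$ be the total weight $\sum e^{-\beta|\sigma|_*}$ of the satisfying configurations whose wildcards lie among the first $i$ variables. Write $Y=Y'+Y^*$, according to whether $\sigma_i\ne*$ or $\sigma_i=*$. Put
$$\Gamma_i=\log^+Y-\log^+Y',\qquad\theta=\min\Big(1,\frac{n\log3}{\beta i}\Big).$$
The $\Gamma_i$ sum to $\log^+Z_\beta-\log^+Z$, and the average of $\theta^{1/4}$ over $i$ is at most $C\beta^{-1/4}$. It is therefore enough to prove
$$\int_0^{\bar\alpha}\mathbb E\,\Gamma_i\,d\alpha\le C(\theta^{1/4}+n^{-1}).\tag{A.1}$$

*Step 1: wildcards are rare.* Let $\rho=Y^*/Y$ if $Y>1$, and $\rho=0$ otherwise. The Gibbs measure associated with $Y$ has entropy $\log Y+\beta\langle|\sigma|_*\rangle\le n\log3$. So $\langle|\sigma|_*\rangle\le n\log3/\beta$ when $Y>1$. By symmetry,
$$\mathbb E[\rho\,;\mathcal B]\le\theta\,\mathbb P(\mathcal B)\tag{A.2}$$
for every event $\mathcal B$ invariant under permutations of the first $i$ variables.

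Let $d$ be the number of clauses containing variable $i$, and let $c_d=\log(2k^d)$. For $h\ge0$ define
$$\mathcal E_h=\{Y>e^h,\ Y'\le e^h/(2k^d)\}.$$
Then
$$\Gamma_i\le\min(\Gamma_i,c_d)+\int_0^{n\log3}\mathbf 1_{\mathcal E_h}\,dh.\tag{A.3}$$
Since $\Gamma_i\le-\log(1-\rho)$, the first term is at most $2(1+c_d)\rho$. The variable $d$ is Poisson with bounded mean. By Cauchy–Schwarz and (A.2), this term has expectation at most $C\theta^{1/2}$.

*Step 2: survival times.* Fix $h\ge0$ and put $z=e^h/2$. Let uniform clauses arrive at rate one, so that the formula at time $\lambda=\alpha n$ is $F_n(\alpha)$. Given the current formula, let $H$ be the expected remaining time until $Y\le2z$. Let $H^*$ be the expected remaining time until $Y^*\le z$. Both are finite, since once every clause has appeared only the all-wildcard configuration can survive. Both are nonincreasing along the process.

For $L>0$, the strong Markov property at the first time that $H\le L$, or that $H^*\le L$, gives
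$$\int_0^\infty\mathbb P(0<H\le L)\,d\lambda\le L,\qquad\int_0^\infty\mathbb P(0<H^*\le L)\,d\lambda\le L.\tag{A.4}$$
On $\mathcal E_h$ we have $\rho\ge1/2$. We also have $0<H\le H^*$, because the inequality $Y'\le z$ persists as clauses are added. Since $H$ is symmetric in the first $i$ variables, (A.2) and (A.4) give
$$\int_0^\infty\mathbb P(\mathcal E_h,\ H\le L)\,d\lambda\le2\theta L.\tag{A.5}$$

*Step 3: long survival times.* Let $\lambda\le\bar\alpha n$ and $L\ge1$. Condition on the formula $F^-$ of clauses avoiding variable $i$. It determines $Y^*$ and $H^*$; suppose that $H^*>L$. Let $A$ give weight $e^{-\beta|\sigma|_*}$ to each configuration of the other variables that satisfies $F^-$ and has its wildcards among the first $i-1$ variables. Its total mass is $e^\beta Y^*>z$.

Consider the clauses containing variable $i$ exactly once, and delete that literal. Those not satisfied by $\sigma_i=\pm$ give a family $\mathcal Q_\pm$ of short clauses. The two families are independent. Each consists of a Poisson number, with bounded mean, of uniform short clauses on the other variables. Put
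$$\mathcal B_\pm=\{A(\mathcal Q_\pm)\le zk^{-|\mathcal Q_\pm|}\}.$$
The event $\mathcal B_\pm$ cannot occur if $\mathcal Q_\pm$ is empty.

Let $\pi$ be the probability that $b$ uniform clauses on the other variables reduce the mass of $A$ to at most $z$. Such clauses arrive at rate at least $2^{-k}$. Grouping them into independent batches of size $b$ gives $H^*\le2^kb/\pi$, that is, $\pi\le2^kb/H^*$. Apply Lemma 3.4 with $g=\lceil(H^*)^{1/3}\rceil$ and $b=g|\mathcal Q_\pm|$, and average over $|\mathcal Q_\pm|$. Since $k\ge3$,
$$\mathbb P(\mathcal B_\pm\mid F^-)\le C\big(g/H^*+g^{-2}\big)\le C(H^*)^{-2/3}.$$

The number of clauses containing variable $i$ more than once is an independent Poisson variable with mean $O(1/n)$. If there is no such clause, then $\mathcal E_h$ implies both $\mathcal B_+$ and $\mathcal B_-$. If there is exactly one, then $\sigma_i=+$ or $\sigma_i=-$ satisfies it, and $\mathcal E_h$ implies at least one of the two events. Therefore
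$$\mathbb P(\mathcal E_h\mid F^-)\le C\big((H^*)^{-4/3}+n^{-1}(H^*)^{-2/3}+n^{-2}\big)\le C\big((H^*)^{-4/3}+n^{-2}\big).$$
Split the range $H^*>L$ dyadically and use (A.4). This gives
$$\int_0^{\bar\alpha n}\mathbb P(\mathcal E_h,\ H>L)\,d\lambda\le C\sum_{j\ge0}(2^jL)^{-4/3}\,2^{j+1}L+\frac Cn\le C\big(L^{-1/3}+n^{-1}\big).\tag{A.6}$$

Take $L=\theta^{-3/4}$ in (A.5) and (A.6). Integrating over $h\in[0,n\log3]$ contributes a factor $n\log3$, while $d\alpha=d\lambda/n$. With (A.3), this proves (A.1). ∎

**Proof of Lemma 4.1.** Let $T$ have $b$ clauses, and explore $F_t$ from $v$. At each of the boundedly many steps, the current variable lies in a Poisson number of new clauses, with mean $k\alpha+O(1/N)$. Each of them is internal with probability $t+O(1/N)$. Up to an error $O(1/N)$, positions and signs are uniform and the other variables are new. Hence
$$\mathbb P(N_r(F_t,v)=T)=\pi_\alpha(T)+o(1).$$
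The subevent $\mathcal A$ on which all $b$ clauses are internal has probability $t^b\pi_\alpha(T)+o(1)$. We may therefore restrict to $\mathcal A$, at a cost $O(1-t)+o(1)$.

Condition on $\mathcal A$ and on the labelled neighbourhood, whose variable set is some $U\subset V_j$. By the independence properties of Poisson processes, the blanks hide independent uniform literals on $V_j\setminus U$. Let $F^\circ$ be obtained by deleting the $b$ clauses. It is independent of these literals. It has the law of $F_t$ conditioned on the event $\mathcal I_U$ that all variables of $U$ are isolated.

By Lemma 3.1, deleting the $b$ clauses or changing the values on $U$ changes $\sum_{v'}\varepsilon_{v'}f_{v'}$ by $O(\varepsilon)$. Summing over the values on $U$ gives
$$\langle f_v\rangle_{F_t}=\frac{\langle W_\tau\rangle_{F^\circ}}{\langle W\rangle_{F^\circ}}+O(\varepsilon).$$
Indeed, the two ratios agree up to a factor $e^{O(\varepsilon)}$ and both lie in $[0,1]$. Drawing the hidden literals from all of $V_j$ costs a further $O(1/N)$.

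It remains to remove the conditioning on $\mathcal I_U$. Let $\Psi(F)\in[0,1]$ be the average of $\langle W_\tau\rangle_F/\langle W\rangle_F$ over short clauses on $V_j$. It is invariant under permutations of $V_j$. Let $J$ be the proportion of $u$-element subsets of $V_j$ that consist of isolated variables. By symmetry,
$$\mathbb E[\Psi(F_t)\mid\mathcal I_U]=\frac{\mathbb E[\Psi(F_t)J]}{\mathbb EJ}.$$
Any $l\le2u$ given variables are all isolated with probability $e^{-k\alpha l}+O(1/N)$. Thus $\mathbb EJ=e^{-k\alpha u}+o(1)$ and $\operatorname{Var}J=o(1)$. The conditional expectation is therefore $\mathbb E\Psi(F_t)+o(1)$, which proves the lemma. ∎
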